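\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{MainTheorem}{Theorem}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}

\begin{document}

\title[Physical measures for $C^1$-generic attractors]{Physical Measures and Pesin's Entropy Formula for the Attractors of $C^1$-Generic Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

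\begin{abstract}
We prove that every attractor of a $C^1$-generic diffeomorphism of a closed manifold supports a unique physical measure. This measure is ergodic and hyperbolic, it satisfies Pesin's Entropy Formula, and it describes Lebesgue almost every orbit in the basin of the attractor. The dimension is arbitrary and no hyperbolicity is assumed. We also prove that a $C^1$-generic diffeomorphism with finitely many chain recurrence classes has finitely many physical measures, whose basins cover almost every point. In particular, a generic robustly transitive diffeomorphism has a single physical measure, with a basin of full volume.
\end{abstract}

\maketitle

{\footnotesize\noindent 2020 \emph{Math. Subj. Class.:} Primary 37C40, 37C20. Secondary 37D30, 37D25, 37D35.}

\section{Introduction}

This paper shows that the statistical description of hyperbolic attractors due to Sinai, Ruelle and Bowen holds for all the attractors of a $C^1$-generic diffeomorphism.

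Palis \cite{Palis} conjectured that a dense set of systems have finitely many attractors, that these attract Lebesgue almost every point, and that each of them supports a physical measure. We prove the last assertion in the $C^1$ topology, generically and in every dimension. We prove all three for generic systems with finitely many chain recurrence classes.

In the $C^1$ setting there is no control of distortion, and physical measures have to be found without absolute continuity. Campbell and Quas \cite{CQ} found them for generic expanding circle maps, and Qiu \cite{Qiu} for generic hyperbolic attractors. Catsigeras, Cerminara and Enrich \cite{CCE1} proved that, under a dominated splitting, the statistical limits of almost every orbit satisfy an entropy inequality. In \cite{CCE2} they introduced the weak pseudo-physical measures, which always exist, and used them to describe the measures that satisfy Pesin's Entropy Formula for a $C^1$ Anosov diffeomorphism. These results produce a set of candidates. What remains to be decided is whether the orbits converge to one of them.

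Beyond uniform hyperbolicity, most results on this question assume a uniformly expanded or contracted bundle, together with a condition on the remaining Lyapunov exponents. We refer to \cite{BV,ABV,HYY}, to the recent criteria in \cite{CM,COSY}, and to \cite{Yang,CYZ} for $C^1$ maps. Generic results without a condition on the exponents were obtained by Tsujii \cite{Tsujii} for partially hyperbolic surface endomorphisms, and by Viana and Yang \cite{VY} for skew-products with circle fibres. Crovisier, Potrie and Sambarino \cite{CPS} proved the generic finiteness of quasi-attractors for partially hyperbolic diffeomorphisms with one-dimensional centre.

A generic attractor may have no uniformly expanded or contracted bundle at all \cite{BV}. Then there is no unstable foliation, and there are no Gibbs $u$-states. By the theorem of Bonatti, D\'{\i}az and Pujals \cite{BDP}, what survives is a dominated splitting $E\oplus F$ such that the volume along $F$ is expanded. We work with this structure alone.

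The proof has three parts. First, we count the intersections of the iterates of a disc almost tangent to $F$ with a disc almost tangent to $E$. This defines a pressure, and we prove that it is upper semicontinuous. It determines a compact set of invariant measures, which we call states, containing the statistical limits of almost every orbit. Second, we choose a perturbation at random, once and for all, at a very small scale. We prove that all the states of the perturbed map behave as if the perturbation were drawn afresh at each iterate. Third, we use such perturbations to show that generically every ergodic state is hyperbolic. The Hopf argument then gives uniqueness.

Several ingredients come from earlier work. Estimating volumes on discs tangent to a cone field is Ma\~n\'e's method \cite{Mane}, used in \cite{CCE1,CCE2}. The passage from smooth maps to generic ones by semicontinuity follows \cite{Qiu,Yang}. Controlling many branches at once by independent perturbations is in the spirit of \cite{Tsujii}. We equalize exponents by the exchange of directions of Bochi and Viana \cite{BoV}, in a uniform version inspired by \cite{Bochi}. We move zero exponents by the mechanism of Shub and Wilkinson \cite{SW} and Baraviera and Bonatti \cite{BB}.

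The full conjecture of Palis is not settled here. We do not treat chain recurrence classes that have no volume expanding bundle, nor the question of stochastic stability.

\subsection{Definitions and Statement of the Results}

Let $M$ be a closed connected Riemannian manifold of dimension $d$, with normalized volume $\Leb$. A property is \emph{$C^r$-generic} if it holds on a residual subset of $\Diff^r(M)$. The word \emph{generic} alone refers to $r=1$.

\begin{Def}[Physical and weak pseudo-physical measures]
Let $\sigma_n(x)=\frac1n\sum_{j=0}^{n-1}\delta_{f^jx}$. The \emph{basin} of a probability $\mu$ is the set of points $x$ with $\sigma_n(x)\to\mu$. The measure $\mu$ is \emph{physical} if its basin has positive volume. Following \cite{CCE2}, it is \emph{weak pseudo-physical} if
$\limsup_n\frac1n\log\Leb\{x:\sigma_n(x)\in\mathcal V\}=0$ for every weak$^*$ neighbourhood $\mathcal V$ of $\mu$.
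\end{Def}

An invariant measure is \emph{hyperbolic} if it has no zero Lyapunov exponent. It satisfies \emph{Pesin's Entropy Formula} if its entropy is the integral of the sum of its positive exponents.

\begin{Def}[Attractors and quasi-attractors]
A \emph{trapping region} is an open set $V$ with $f(\overline V)\subset V$. An \emph{attractor} is a transitive set of the form $\bigcap_{n\ge0}f^n(V)$ for a trapping region $V$, and its \emph{basin} is $\bigcup_{n\geq0}f^{-n}(V)$. By a \emph{class} we mean a chain recurrence class. A \emph{quasi-attractor} is a class that has a basis of neighbourhoods made of trapping regions.
\end{Def}

\begin{MainTheorem}\label{thm1}
Every attractor $\Lambda$ of a $C^1$-generic diffeomorphism supports a unique physical measure $\mu$. Moreover:

\noindent\textsc{a)} $\mu$ is ergodic and hyperbolic, and its support is $\Lambda$.

\noindent\textsc{b)} $\mu$ satisfies Pesin's Entropy Formula.

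\noindent\textsc{c)} Lebesgue almost every point in the basin of $\Lambda$ is in the basin of $\mu$.
\end{MainTheorem}

\begin{MainTheorem}\label{thm2}
Let $f$ be a $C^1$-generic diffeomorphism with finitely many classes.

\noindent\textsc{a)} $f$ has finitely many physical measures, one on each attractor, and their basins cover Lebesgue almost every point of $M$.

\noindent\textsc{b)} In some $C^1$-neighbourhood of $f$, every $C^\infty$-generic diffeomorphism has the same number of physical measures as $f$. They are ergodic and hyperbolic, they satisfy Pesin's Entropy Formula, and their basins cover almost every point.
\end{MainTheorem}

\begin{Cor}\label{cor}
A generic $C^1$-robustly transitive diffeomorphism has exactly one weak pseudo-physical measure. It is physical, its support is $M$, and its basin has full volume.
\end{Cor}

\begin{Def}[Volume expanding splittings]
A continuous invariant splitting $E\oplus F$ over a compact invariant set, with nonzero bundles of constant dimension, is \emph{dominated} if $\|Df^n|_{E_x}\|\,\|(Df^n|_{F_x})^{-1}\|\le\frac12$ for some $n$ and all $x$. Its \emph{index} is $\dim F$. It is \emph{volume expanding} if, in addition, $|\det Df^n|_F|\geq2$ for some $n\geq1$.
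\end{Def}

The preceding statements will be deduced from the following theorem and its proof.

\begin{MainTheorem}\label{thm3}
Let $f$ be $C^1$-generic and let $\Lambda$ be a class with a volume expanding dominated splitting. Then one of the following holds:

\noindent\textsc{a)} The set of points $x$ with $\omega(x)\subset\Lambda$ has zero volume.

\noindent\textsc{b)} $\Lambda$ is a quasi-attractor. It is the support of an ergodic hyperbolic measure that satisfies Pesin's Entropy Formula and whose basin contains almost every point of a neighbourhood of $\Lambda$.
\end{MainTheorem}

\subsection{Organization of the paper}
Section \ref{s2} defines the states and proves their general properties. Section \ref{s3} constructs the random perturbations. Section \ref{s4} proves that generically the ergodic states are hyperbolic, and ends with the proofs of the three theorems.

\section{Properties of the intersection pressure}\label{s2}

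\subsection{Connecting orbits and states}

Let $\Lambda$ be a compact invariant set of $f\in\Diff^1(M)$ with a dominated splitting $E\oplus F$ of index $u$. We use an adapted metric \cite{Gourmelon}, and approximate $E$ and $F$ near $\Lambda$ by smooth bundles with the same names. Differences of nearby points are taken in exponential charts.

There are disjoint cone fields $\cC^E,\cC^F$ near $\Lambda$, a Lipschitz function $c$, and constants $\gamma,\rho_0>0$ with the following property. If $g$ is $C^1$-close to $f$ and $x,y$ are near $\Lambda$, with $d(x,y)\le\rho_0$, then
\begin{equation}\label{cones}
\begin{aligned}
y-x\in\cC^F&\ \Longrightarrow\ gy-gx\in\cC^F,\quad d(gx,gy)\ge e^{c(x)+\gamma}d(x,y),\\
gy-gx\in\cC^E&\ \Longrightarrow\ y-x\in\cC^E,\quad d(gx,gy)\le e^{c(x)-\gamma}d(x,y).
\end{aligned}
\end{equation}
The invariance of the cones is strict, and $c$ may be evaluated at any point within $\rho_0$ of $x$.

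An \emph{$F$-disc} is a $C^1$ disc of dimension $u$ and diameter at most $\rho_0$, tangent to a slightly narrower invariant cone around $F$. It is \emph{flat} if it is the exponential image of a ball in some $F_x$. We define $E$-discs in the same way.

We shall need orbits $x_t=g_t(x_{t-1})$, $1\le t\le n$, of sequences of maps $g_t$ close to $f$. All orbits in this section stay near $\Lambda$. An orbit \emph{connects} the $F$-disc $D$ to the $E$-disc $D'$ if $x_0\in D$ and $x_n\in D'$. By \eqref{cones},
\begin{equation}\label{sep}
\text{distinct orbits connecting $D$ to $D'$ are more than $\rho_0$ apart at some time.}
\end{equation}

The \emph{height} of an orbit at time $t$ is $h_t=\sum_{j<t}c(x_j)$. If distances at time $t$ are multiplied by $e^{-h_t}$, the orbit becomes uniformly hyperbolic. So the usual graph transform gives the following shadowing property, for small $\rho$ and a constant $C$.

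\smallskip
\noindent\textsc{(S)} \emph{Let $x_a,\dots,x_b$ be an orbit with maximal height $h^*$. Suppose that $D$ and $D'$ contain discs of radius $C\rho$, centred within $\rho e^{h_a-h^*}$ of $x_a$ and within $\rho e^{h_b-h^*}$ of $x_b$ respectively. Then some orbit connecting $D$ to $D'$ stays within $C\rho$ of the given one.}
\smallskip

For a continuous function $\varphi$, write $S_n\varphi=\sum_{t<n}\varphi(x_t)$. The \emph{$\varphi$-weight} of an orbit is
$$e^{S_n\varphi}\,\big|\det D(g_n\circ\dots\circ g_1)|_{F_{x_0}}\big|^{-1}.$$
By domination, replacing $F_{x_0}$ by another plane in the cone changes the weight by a bounded factor. Hence weights are multiplicative up to a bounded factor.

\begin{Def}[Intersection pressure and states]
For a neighbourhood $U$ of $\Lambda$, let $Z_n(U,\varphi)$ be the supremum, over $D$ and $D'$, of the total $\varphi$-weight of the $f$-orbits of length $n$ in $U$ that connect $D$ to $D'$. Put
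$$P(f,\Lambda,\varphi)=\inf_U\ \limsup_{n\to\infty}\frac1n\log Z_n(U,\varphi).$$
A \emph{state} is an invariant probability $\nu$ on $\Lambda$ such that $\int\varphi\,d\nu\le P(f,\Lambda,\varphi)$ for every continuous $\varphi$. The set of states is denoted by $G(f,\Lambda)$.
\end{Def}

These notions depend on the index $u$, but not on the auxiliary choices, because a bounded number of iterates at each end brings the discs into any narrower cones.

\subsection{Technical Lemmas}

The numbers $Z_n$ are not obviously submultiplicative, since $E$ need not be contracted and $F$ need not be expanded. The next lemma replaces submultiplicativity. It describes an orbit piece by piece, in an order dictated by the heights.

Let $A$ and $C_1$ be large constants. Given a small $\rho$ and a large integer $T$, put $m=(A-2)T$. An $E$-disc of radius $C_1\rho$ centred at $x$ is \emph{standard} in two cases: if it is flat; or if its first $m$ images stay within $O(\rho)$ of those of $x$, and the last one lies in the flat $E$-disc centred at the $m$-th image of $x$. Standard $F$-discs are defined in the same way with preimages.

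\begin{Lem}[Coding]\label{coding}
There is a constant $C$, independent of $n,\rho,T$ and of the maps, with the following property. The orbits of length $n$ that connect $D$ to $D'$ can be divided into at most $T^{C(n/T+1)}$ families. For each family, $[0,n]$ is cut into at most $C(n/T+1)$ intervals $I_1,I_2,\dots$ of length at most $AT$, not listed chronologically, and each orbit $x$ has a code $(z_1,z_2,\dots)$ such that:

\noindent\textsc{a)} $z_i$ is an orbit on $I_i$ that stays within $\rho$ of $x$. The code determines $x$.

\noindent\textsc{b)} The letters $z_1,\dots,z_{i-1}$ determine at most $\rho^{-C}$ pairs of standard discs, and $z_i$ connects the inner halves of one of these pairs. There are at most two exceptional indices $i$, for which $z_i$ lies instead in a fixed set of cardinality at most $\rho^{-C}e^{CT}$.
\end{Lem}

\begin{proof}
Let $\beta=\max|c|$. Call $[a,b]$ a \emph{valley} of $x$ if $h_t\le\min(h_a,h_b)$ for $a<t<b$. In that case $|h_a-h_b|\le\beta$. Call $[a,n]$ a \emph{slope} if $h_t\le h_a$ on it. We cut $[0,n]$ at a time of maximal height. The right part is a slope. The left part is treated in the same way after reversing time and exchanging $E$ and $F$. We subdivide valleys and slopes as long as their length exceeds $AT$, by the following two rules.

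For a valley $[a,b]$, let $t$ maximize $h$ on $[a+T,b-T]$. Let $s$ be the last time in $[a,a+T]$ with $h_s\ge h_t$, and $s'$ the first time in $[b-T,b]$ with $h_{s'}\ge h_t$. Then $[s,t]$ and $[t,s']$ are valleys. We call $[a,s]$ and $[s',b]$ the \emph{rims}.

For a slope $[a,n]$, let $t$ maximize $h$ on $[a+T,n]$, and define $s$ as before. Then $[s,t]$ is a valley, $[t,n]$ is a slope, and $[a,s]$ is the rim.

In both rules we list the pieces of the two inner intervals first, and the rims afterwards. Each inner interval is shorter than its parent by at least $T$. By induction, an interval of length $L$ undergoes at most $\max(0,2L/T-1)$ subdivisions. A family consists of the orbits having the same tree of subdivisions and the same cut points. This gives the two stated counts.

We define the letters in order. The two terminal slopes are the exceptional intervals; on them we use orbits starting in a net of mesh $\rho e^{-CT}$. On a terminal valley both endpoints have maximal height up to $\beta$. So \textsc{(S)} provides $z_i$, connecting flat discs centred at points of a net of mesh $\rho/C$.

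Consider a rim $[a,s]$, and put $s'=n$ if it comes from a slope. Then $s'-s\ge m$, and $h\le h_s+\beta$ on $[s,s']$. Among the orbits of the family with the given previous letters, choose one, $x$. Any other, $y$, is within $2\rho$ of $x$ on $[s,s']$. Since $h\le h_s+\beta$, the backward graph transform along $x_s,\dots,x_{s+m}$ gives a standard $E$-disc $\Delta$ centred at $x_s$. Join $y_s$ to a point $w_s\in\Delta$ by a segment in the direction of $F$, of length $l$. We claim that
\begin{equation}\label{aligned}
l\le C\rho e^{-\gamma m}.
\end{equation}
Indeed, \eqref{cones} gives
$$d(w_{s+m},x_{s+m})\le C\rho\, e^{h_{s+m}-h_s-\gamma m},\qquad
d(w_{s+m},y_{s+m})\ge l\, e^{h_{s+m}-h_s+\gamma m}.$$
If \eqref{aligned} fails, the second distance is much larger than the first. Then $y_t-x_t\in\cC^F$ for $s+m\le t\le s'$, and
$d(x_{s'},y_{s'})\ge\frac12 l\,e^{h_{s'}-h_s+\gamma m}$.
For a valley this contradicts $d(x_{s'},y_{s'})\le2\rho$. For a slope it contradicts $x_n,y_n\in D'$.

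On the rim the height is maximal at $a$ and varies by at most $\beta T$. If $A$ is large, \eqref{aligned} and \textsc{(S)} show that $y$ is shadowed within $\rho$ by an orbit that connects a flat $F$-disc of the net to $\Delta$. This orbit is $z_i$. The other rims are symmetric. Finally, the code determines the orbit by \eqref{sep}.
\end{proof}

We use the lemma by summing over the codes, the last letter first. This bounds the total weight of a family by a product with one factor for each interval.

\begin{Lem}\label{basic}
\textsc{a)} If $p>P(f,\Lambda,\varphi)$, there are $C$ and neighbourhoods $\cN$ of $f$ and $U$ of $\Lambda$ such that, for every sequence of maps in $\cN$, the orbits of length $n$ in $U$ connecting two given discs have total $\varphi$-weight at most $Ce^{pn}$. Also,
\begin{equation}\label{volume}
\int_{\{x_0,\dots,x_n\in U\}}e^{S_n\varphi}\,d\Leb(x_0)\le Ce^{pn}.
\end{equation}

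\noindent\textsc{b)} The pressure and the compact convex set $G(f,\Lambda)$ are upper semicontinuous in $(f,\Lambda)$. For almost every $x$ with $\omega(x)\subset\Lambda$, all limit points of $\sigma_n(x)$ are states.

\noindent\textsc{c)} If $\Lambda'\subset\Lambda$ is compact and invariant, then $G(f,\Lambda')$ consists of the elements of $G(f,\Lambda)$ supported in $\Lambda'$.

\noindent\textsc{d)} If $P(f,\Lambda,0)\le0$, almost every ergodic component of a state is a state.

\noindent\textsc{e)} If $f$ is $C^\infty$, every state satisfies $h_\nu(f)\ge\int\log|\det Df|_F|\,d\nu$.
\end{Lem}

\begin{proof}
\textsc{a)} Take $\delta>0$ and $U'$ such that $Z_n(U',\varphi)\le C_\delta e^{(p-3\delta)n}$ for all $n$. Take $\rho$ so small that the weights of $\rho$-close orbits of length $n$ differ by a factor at most $Ce^{\delta n}$, and take $U$ whose $2\rho$-neighbourhood lies in $U'$. Next take $T$ so large that the constants $C_\delta$, $\rho^{-C}$ and $T^C$, paid once for each interval, cost at most $Ce^{\delta n}$ in total. If $\cN$ is small enough, \textsc{(S)} shadows each non-exceptional letter by an $f$-orbit of comparable weight connecting the same discs. Distinct letters for one pair of discs give distinct $f$-orbits, by \eqref{sep}. Lemma \ref{coding} now gives the first bound.

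For \eqref{volume}, cover $U$ by finitely many boxes, each foliated by $F$-discs and by $E$-discs. On each $F$-disc, apply the area formula to the map that sends $x_0$ to the $E$-disc containing $x_n$.

\textsc{b)} Semicontinuity follows from \textsc{a)}. The last assertion follows from \eqref{volume}, Markov's inequality and the Borel--Cantelli Lemma, applied to a countable dense set of functions.

\textsc{c)} Let $\psi\ge0$ vanish on $\Lambda'$ and equal $1$ outside a small neighbourhood $U'$ of $\Lambda'$. Estimate the $(\varphi-L\psi)$-weights as in \textsc{a)}. Letters that stay within $\rho$ of $U'$ are controlled by $P(f,\Lambda',\varphi)$. The others contribute at most $\rho^{-C}e^{CT-L}$ per interval. Hence $\inf_LP(f,\Lambda,\varphi-L\psi)\le P(f,\Lambda',\varphi)$, which gives the nontrivial inclusion.

\textsc{d)} Suppose $P(f,\Lambda,\varphi)\le0$ and put $\psi_L=(S_L\varphi/L)^+$. For the intervals of Lemma \ref{coding},
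$$S_n\psi_L\le\sum_i(S_{I_i}\varphi)^++C(nT/L+L),\qquad e^{(S_I\varphi)^+}\le1+e^{S_I\varphi}.$$
The argument of \textsc{a)}, with $L\gg T$, gives $\limsup_LP(f,\Lambda,\psi_L)\le0$. So $\int\psi_L\,d\nu\to0$ for every state $\nu$. By Birkhoff's Theorem, $\varphi$ has nonpositive integral for almost every component of $\nu$. It suffices to know this for a countable dense set of such $\varphi$.

\textsc{e)} Let $J=\log|\det Df|_F|$. By \eqref{sep} and the variational principle, $P(f,\Lambda,\varphi)$ is at most the supremum of $h_\mu(f)+\int(\varphi-J)\,d\mu$ over the invariant measures on an arbitrarily small compact neighbourhood of $\Lambda$. The entropy is affine and upper semicontinuous \cite{Newhouse}, so the assertion follows by convex duality.
\end{proof}

Assume now that the splitting is volume expanding. Then there is $J_0>0$ such that every orbit of length $n$ has $0$-weight at most $Ce^{-J_0n}$. Put $c_0=J_0/20$ and $P^+=\max(0,P(f,\Lambda,0))$. An orbit of length $n$ is \emph{$(R,r)$-repetitive} if each of the points $x_0,\dots,x_{n-1}$ lies within $r$ of the set $R$ or of another of these $n$ points.

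\begin{Lem}[Repetitive orbits]\label{repetitive}
There are neighbourhoods $\cN$ of $f$ and $U$ of $\Lambda$ such that the following holds for all $g\in\cN$ and all large $N$. If $n\le N$, $\#R\le N$ and $r\le e^{-\log^3N}$, then the $(R,r)$-repetitive $g$-orbits of length $n$ in $U$ that connect two given discs have total $0$-weight at most
$$e^{C\log^2N}e^{(P^+-c_0)n}.$$
\end{Lem}

\begin{proof}
Fix $\delta\ll J_0$. Consider first the connecting orbits that stay within $\rho_0/4$ of prescribed points during $k$ prescribed time intervals, of total length $n'$. Their total weight is at most
\begin{equation}\label{prescribed}
C_2\,e^{(P^++\delta)n-J_0n'+C_2k}.
\end{equation}
To see this, repeat the proof of Lemma \ref{basic}\textsc{a)}. If $I_i$ lies in a prescribed interval, each standard pair admits at most one relevant letter, by \eqref{sep}, and its weight is at most $Ce^{-J_0|I_i|}$. These intervals $I_i$ have total length at least $n'-2kAT$.

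Now let $x$ be repetitive. Put $l=\lfloor\log^2N\rfloor$ and $r'=e^{Cl}r$. Choose a maximal system of disjoint time windows of length $l$ in which each window is of one of two kinds. Either its initial point is within $r'$ of $R$, or it is paired with another window and their initial points are within $r'$ of each other. Call $t$ \emph{free} if $[t,t+3l)$ lies in $[0,n)$ and misses all the windows.

At a free time the orbit is not within $r$ of $R$. Nor can two free times $t<t'$ satisfy $d(x_t,x_{t'})\le2r$. Indeed, if $t'-t\ge l$, we could add the pair of windows starting at $t$ and $t'$. Otherwise we could add those starting at $t$ and $t+j(t'-t)$, where $l\le j(t'-t)<2l$. Thus repetitiveness gives an injection from the free times to the other times. So at least $n/2$ times are not free, and the windows have total length at least $n/8-l$.

There are at most $N^{C(n/l+1)}$ possible systems of windows, including the pairings and the points of $R$. Fix one, and apply Lemma \ref{coding} with a new fixed $T\gg C_2/\delta$. Corresponding times of paired windows lie in different intervals $I_i$, because $l>AT$. Call \emph{late} the one whose interval comes later in the list. Call late also all the times in windows of the first kind. There are at least $n/16-l$ late times.

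At a late time of $I_i$, the position of $z_i$ is determined within $\rho_0/4$ by $R$ and by the previous letters. The late times form at most $C(n/T+1)$ runs inside the intervals $I_i$. Apply \eqref{prescribed} to each letter and multiply. The result, summed over the families and the systems of windows, is at most
$e^{Cl}\,e^{(P^++C\delta)n-J_0n/16}$.
\end{proof}

\section{States of random perturbations}\label{s3}

For a compact set $K$, let $\Lambda_f(K)=\bigcap_{n\in\mathbb Z}f^n(K)$. Let $\cU(K,u)$ be the open set of diffeomorphisms for which $\Lambda_f(K)$ has a volume expanding dominated splitting of index $u$. We abbreviate $G(f,K)=G(f,\Lambda_f(K))$ and $P^+(f,K)=\max(0,P(f,\Lambda_f(K),0))$. Both are upper semicontinuous in $f$.

Embed $M$ in $\mathbb R^q$, and let $\Pi$ be the nearest point projection onto $M$. A \emph{pattern} is a smooth map $V:M\times\mathbb R^q\to\mathbb R^q$ with $V(x,\zeta)\in T_xM$ and $V(x,\zeta)=0$ for $|\zeta|\ge1$. Put
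$$\mathsf A(x,\zeta)=\partial_\zeta V(x,\zeta)|_{T_xM}.$$
Take a Poisson process of unit intensity in $\mathbb R^q$, and let $\Sigma$ be the set of its points that have no other point within distance $2$. For $x\in\mathbb R^q$, let $\zeta(x)=x-z$ if $|x-z|<1$ for some $z\in\Sigma$, and let $\zeta(x)$ be a fixed unit vector otherwise. The law of $\zeta(x)$ does not depend on $x$, and on the open unit ball it is a positive multiple of volume. Below, $\zeta_0,\zeta_1,\dots$ are independent vectors with this law.

\begin{Prop}\label{random}
Let $f_0\in\cU(K,u)$.

\noindent\textsc{a)} There are smooth $g_k\to f_0$ in $C^1$ with
$$\limsup_k P^+(g_k,K)\le\max(0,P^+(f_0,K)-c_0).$$

\noindent\textsc{b)} Suppose $P^+(f_0,K)=0$. There are a neighbourhood $\cN$ of $f_0$ and $\eps_0>0$ with the following property. For every $f\in\cN$, every compact $K'\subset K$ and every pattern with $|\partial_\zeta V|<\eps_0$, there are smooth diffeomorphisms $g_k\to f$ in $C^0$ such that:
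\begin{itemize}
\item[(i)] The distance from $Dg_k(x)$ to $\{Df(x)(I+\mathsf A(x,\zeta)):\zeta\in\mathbb R^q\}$ tends to zero uniformly in $x$.
\item[(ii)] If $\nu_k\in G(g_k,K')$ converge to $\nu$ along a subsequence, then $\nu$ is a state of $f$ for every dominated splitting of $\Lambda_f(K')$.
\item[(iii)] For such a subsequence and every $n$, the law of $\big(x,(Dg_k(g_k^jx))_{0\le j<n}\big)$ under $\nu_k$ converges to the law of
$$\big(x,\ (Df(f^jx)(I+\mathsf A(f^jx,\zeta_j)))_{0\le j<n}\big),$$
where $x$ has law $\nu$ and is independent of the $\zeta_j$.
\end{itemize}
If the unperturbed map is smooth, and $V=0$ in case \textsc{b)}, the convergence can be taken in any prescribed topology $C^s$, $s<\infty$.
\end{Prop}

\begin{proof}
We prove both parts together, taking $f=f_0$, $K'=K$ and $V=0$ in case \textsc{a)}. We choose $\cN$ and $\eps_0$ so that Lemma \ref{repetitive}, for $f_0$, applies to all the maps and orbits below. Write $P^+=P^+(f_0,K)$.

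\smallskip\noindent\emph{Step 1: the random map.} Let $\theta\to0$, and for a small constant $\kappa_0>0$ put
$$\theta'=e^{-\sqrt{|\log\theta|}},\qquad \ell=\lfloor\kappa_0|\log\theta|\rfloor,\qquad T=\ell^2,\qquad N=T^4,\qquad\rho=\theta^2.$$
Then $(\theta')^{-1}=e^{o(\ell)}$, $\theta^{-1}=e^{o(T)}$ and $\theta'\ll e^{-\log^3N}$.

Fix $s\ge2$ and a smooth compactly supported partition of unity $(\chi_a)_{a\in\mathbb Z^q}$ made of translates. Define
$$\mathsf N_r(x)=\Pi\Big(x+r^{s+1}\sum_a\chi_a(x/r)v_a\Big),\qquad
H(x)=\Pi\big(x+\theta V(x,\zeta(x/\theta))\big),$$
where the $v_a$ are independent and uniform in the unit ball. Let
$$g=f_\theta\circ H\circ\mathsf N_\theta\circ\mathsf N_{\theta'},$$
the three random factors being independent. Here $f_\theta\to f$ in $C^1$ is a smooth approximation with $C^2$ norm at most $1/\theta$, and $f_\theta=f$ if $f$ is smooth. Every realization is a diffeomorphism with $C^2$ norm $O(1/\theta)$. Assertion (i) and the last sentence of the proposition hold for all realizations.

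The random \emph{variables} are the vectors $v_a$ and the Poisson configurations in unit cubes. They are independent. The restriction of $g$ to $B(x,\theta)$ is found by \emph{reading} a bounded number of them. Two points read a common variable of $\mathsf N_{\theta'}$ only if they are within $C_3\theta'$. They read a common variable of the other two factors only if they are within $C_3\theta$.

In case \textsc{a)} we take $\varphi=0$. In case \textsc{b)} we consider two kinds of functions $\varphi$.

The first kind is a continuous function with negative pressure on $\Lambda_f(K')$, for some dominated splitting of this set. The second kind is
$$\varphi(x)=\Phi(x,\mathsf A_0,\dots,\mathsf A_{n_0-1})-\EE\,\Phi\big(x,(\mathsf A(f^jx,\zeta_j))_{j<n_0}\big),$$
where $\Phi$ is Lipschitz and $\mathsf A_j$ is the value of $\mathsf A$ used by $g$ at $g^jx$. It has Lipschitz constant $O(1/\theta)$. In its Birkhoff sums we omit the last $n_0$ terms, at a bounded cost.

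We shall show that, for each $\varphi$ and each $\eta>0$, with probability tending to one,
\begin{equation}\label{goal}
\int\varphi\,d\nu\le C\eta\quad\text{for all }\nu\in G(g,K').
\end{equation}
A diagonal argument over countably many $\varphi$ then gives (ii) and (iii). Let $U$ be a small neighbourhood of $\Lambda_f(K')$, chosen so that \eqref{volume} holds with $p=0$ if $\varphi$ is of the first kind. Every event and expectation below is restricted to orbits that stay in $U$ up to the time considered.

\smallskip\noindent\emph{Step 2: returns of one orbit.} Suppose that we have already read the variables along a set $R$ of at most $N/2$ points, which is a union of orbit segments of length at least $2\ell$. Condition on this information, and let $D,D'$ be discs of radius at least $\rho$ determined by it. Choose $x_0$ uniformly in $D$, and follow its orbit up to a time $n\le AT$, reading the variables when they are needed.

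A time $t<b$ is \emph{isolated in $[0,b)$} if $x_t$ is farther than $C_3\theta'$ from $R$ and from all the other points $x_j$ with $j<b$. We say that $(\tau,b)$ is an \emph{episode} if $\tau$ is the last isolated time in $[0,b)$, with $\tau=-1$ if there is none. For $\tau\ge0$ we claim that, given all that has been read before reaching $x_\tau$,
\begin{equation}\label{episode}
\mathbb P\big((\tau,b)\text{ is an episode}\big)\le(\theta')^{-C}e^{(P^+-c_0)(b-\tau)}.
\end{equation}
If we also require $d(x_b,D')<\epsilon$, the bound gains a factor $\epsilon^u$.

To prove this, choose $a$ with $\chi_a(x_\tau/\theta')\ge1/C$. On the event considered, the variable $v_a$ of $\mathsf N_{\theta'}$ is read at time $\tau$ and at no other time before $b$. Condition on all the other variables. Then $x_{\tau+1}$ has density at most $(\theta')^{-C}$. On the event, its subsequent orbit is an orbit of the fixed map obtained by setting $v_a=0$. It is repetitive for the set $R\cup\{x_0,\dots,x_\tau\}$ and the radius $C_3\theta'$. Lemma \ref{repetitive} and the area formula give \eqref{episode}, as in the proof of \eqref{volume}. For the extra factor, integrate only over the translates of a slightly enlarged $D'$ that fill its $\epsilon$-neighbourhood. If $\tau=-1$ we use the density of $x_0$ in $D$, and the bounds hold with $\theta^{-C}$ in place of $(\theta')^{-C}$.

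\smallskip\noindent\emph{Step 3: statistics of one orbit.} This step concerns case \textsc{b)}, so $P^+=0$. We prove that for some $\kappa>0$ independent of $\theta$, and all $\tau\le AT$,
\begin{equation}\label{deviation}
\mathbb P(S_\tau\varphi>\eta T)\le e^{-\kappa T}.
\end{equation}
Call $t$ \emph{old} if $x_t$ is within $C_3\theta'$ of $R$ or of an earlier point. Call it \emph{stale} if the same holds with $\theta$ in place of $\theta'$. A \emph{long run} is a maximal interval of at least $\ell$ old times in $[0,\tau)$. Since $\kappa_0$ is small, points within $C_3\theta$ remain within $\theta'$ for $\ell$ iterates in either direction. So every stale time lies in a long run, or within $\ell$ of $0$ or $\tau$.

The long runs are covered by disjoint episodes of length at least $\ell$. To see this, let $b$ be the time following the last long run, take the episode $(\tau',b)$, and continue to the left of $\tau'$, which is not old. Apply \eqref{episode} to these episodes successively. Each has at most $(AT+2)^2=e^{o(\ell)}$ possible positions. Hence, for every $\eta_1>0$, the probability that the long runs have total length greater than $\eta_1T$ is at most $e^{-c_0\eta_1T/2}$, once $\theta$ is small.

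Suppose that their total length is at most $\eta_1T$, where $\eta_1\ll\eta$, and condition on $\mathsf N_{\theta'}$. At a time that is not stale, the variables of $H$ and $\mathsf N_\theta$ are new.

Let $\varphi$ be of the second kind. Replace the vectors $\zeta$ used at stale times by independent copies when evaluating $\Phi$. This changes $S_\tau\varphi$ by at most $C\eta_1T+o(T)$. Up to $o(T)$, what remains is a sum of $n_0$ martingales with bounded increments. Azuma's inequality gives \eqref{deviation}.

Let $\varphi$ be of the first kind. On a given interval without stale times, the orbit is distributed as an orbit of the maps obtained from $g$ by resampling $\mathsf N_\theta$ at each step and replacing $H$ by $x\mapsto\Pi(x+\theta V(x,\zeta_j))$. These maps converge to $f$ in the $C^1$ topology. After the first step the position has density at most $\theta^{-C}$ and is independent of the later maps. By \eqref{volume}, the interval contributes a factor at most $\theta^{-C}=e^{C'\ell}$ to the expectation of $e^{S_\tau\varphi}$. There are at most $\eta_1T/\ell+1$ intervals between the long runs, with $e^{o(T)}$ possible positions. So the expectation is at most $e^{C\eta_1T+o(T)}$, and Markov's inequality gives \eqref{deviation}.

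\smallskip\noindent\emph{Step 4: all standard discs at once.} In case \textsc{b)} fix $\alpha>0$ with $\alpha A\sup|\varphi|<\min(\kappa,c_0)$. In case \textsc{a)} take $\alpha=0$. Split according to the last episode $(\tau,n)$, and use \eqref{episode} after $\tau$ and \eqref{deviation} before it. We obtain
\begin{equation}\label{oneorbit}
\epsilon^{-u}\,\EE\big[e^{\alpha S_n\varphi};\ d(x_n,D')<\epsilon\big]\le B_n:=\exp\big(\alpha\eta T+o(T)+n\max(0,P^+-c_0)\big).
\end{equation}
This bound is uniform in $\epsilon$, in $R$ and in the values already read.

Take $\epsilon=e^{-C_4T}$ with $C_4$ large. For a standard pair and $2\ell\le n\le AT$, let
$$Y=\epsilon^{-u}\int_De^{\alpha S_n\varphi}\,\mathbf 1_{\{x_0,\dots,x_n\in U,\ d(x_n,D')<\epsilon\}}\,d\Leb_D(x_0).$$
Distortion is bounded at this scale, so each letter connecting the inner halves of $D,D'$ contributes to $Y$ at least a constant times its $\alpha\varphi$-weight. By \eqref{sep} these contributions are disjoint.

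A standard disc is flat or is determined by a reference orbit of length $m$, and by the variables read along it. It depends on the initial point of that orbit with Lipschitz constant $e^{O(T)}$. The preceding comparison therefore remains true if the centres and the initial points are replaced by points of a fixed net of mesh $e^{-C_5T}$, with $C_5\gg C_4$. This leaves only $e^{O(T)}$ random variables $Y$ to control. We set $Y=0$ when the chosen points do not define such discs.

For each of them, read the reference orbits first. Write $Y^{T^2}$ as an integral over $T^2$ points of $D$, and read their orbits one after another, adding each to $R$. Applying \eqref{oneorbit} to each orbit gives $\EE\,Y^{T^2}\le B_n^{T^2}$. Hence $\mathbb P(Y>eB_n)\le e^{-T^2}$. So, with probability tending to one, the letters of length $n$ for every standard pair have total weight at most $CB_n$. For $n<2\ell$ the bound $e^{O(\ell)}=e^{o(T)}$ follows from \eqref{sep}.

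Finally apply Lemma \ref{coding} to $g$. The factors $\rho^{-C}T^C$ are $e^{o(T)}$, and the distortion of weights at scale $\rho=\theta^2$ is $e^{o(1)}$ per iterate. Thus
$$P(g,\Lambda_g(K'),\alpha\varphi)\le C\alpha\eta+o(1)+\max(0,P^+-c_0).$$
This proves \textsc{a)}. In case \textsc{b)}, dividing by $\alpha$ gives \eqref{goal}.
\end{proof}

Fix a countable family $\cK$ of compact sets that contains a basis of neighbourhoods of every compact subset of $M$. From now on, a \emph{state} means a state for a volume expanding splitting of a fixed index $u$. By Lemma \ref{basic}\textsc{c)}, this notion does not depend on the invariant set that carries the measure.

\begin{Cor}\label{generic}
Let $f$ be $C^r$-generic, with $r=1$ or $r=\infty$.

\noindent\textsc{a)} If $K\in\cK$ and $f\in\cU(K,u)$, then $P^+(f,K)=0$ and $G(\cdot,K)$ is continuous at $f$ in the $C^r$ topology. Almost every ergodic component of a state is a state, and states have no atoms.

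\noindent\textsc{b)} If $r=\infty$, then $h_\nu(f)\ge\int\log|\det Df|_{F'}|\,d\nu$ for every state $\nu$ and every dominated splitting $E'\oplus F'$ over its support.
\end{Cor}

\begin{proof}
A semicontinuous map has a residual set of continuity points. At a continuity point of $P^+(\cdot,K)$, Proposition \ref{random}\textsc{a)} forces $P^+=0$. So Lemma \ref{basic}\textsc{d)} applies. By \eqref{sep}, a periodic orbit has pressure at most $-J_0$ for $\varphi=0$, so it carries no state.

For \textsc{b)}, choose a neighbourhood $K\in\cK$ of $\supp\nu$ such that both splittings extend to $\Lambda_f(K)$. Apply Proposition \ref{random}\textsc{b)} with $V=0$ and $s$ arbitrarily large. By continuity of $G(\cdot,K)$ and by (ii), $\nu$ is a limit of states for $E'\oplus F'$, and hence is one. Now use Lemma \ref{basic}\textsc{e)}.
\end{proof}

\section{Hyperbolicity and uniqueness of the states}\label{s4}

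We call an ergodic state \emph{good} if it is hyperbolic and its splitting into stable and unstable Oseledets spaces extends to a dominated splitting over its support. The aim of this section is the following result.

\begin{Thm}\label{allgood}
For a $C^1$-generic diffeomorphism, every ergodic state is good.
\end{Thm}

\subsection{Previous known properties}

\noindent\textsc{(K1) Generic dynamics.} For generic $f$ the periodic orbits are hyperbolic, and the connecting lemma for pseudo-orbits \cite{BC} has the following consequences. The closure of the unstable manifold of a periodic orbit has a basis of trapping neighbourhoods. If $O_1,O_2$ are periodic orbits in the same class and $\dim W^u(O_2)\ge\dim W^u(O_1)$, then $W^u(O_2)$ and $W^s(O_1)$ have a transverse intersection.

\smallskip\noindent\textsc{(K2) Isolated classes.} For generic $f$, an isolated class that is neither a sink nor a source has a volume expanding dominated splitting \cite{BDP,Abdenur,BC}; see also \cite[Chapters 7 and 10]{BDV}.

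\smallskip\noindent\textsc{(K3) Invariant manifolds of uniform size.} Let $\mu$ be ergodic and hyperbolic, with its stable and unstable spaces forming a dominated splitting over its support. There are hyperbolic periodic points $q_1,\dots,q_l$, of the same unstable dimension, with the following property. Let $g$ be $C^1$-close to $f$, and let $\sigma$ be an ergodic measure of $g$, close to $\mu$ and supported near $\supp\mu$. Then $\sigma$ is hyperbolic with the same unstable dimension, and it is \emph{linked} to some $q_a$. This means that, on a set of positive $\sigma$-measure, the local stable and unstable manifolds cross transversally those of the continuation of $q_a$. The measure $\mu$ is linked to all the $q_a$.

Indeed, the maximal ergodic theorem and the plaque families give local manifolds of a uniform radius on a set of $\sigma$-measure greater than $3/4$ \cite{ABV,ABC}. The shadowing lemma of Liao and Gan \cite{Gan} gives periodic points with manifolds of uniform radius near $\mu$-almost every such point. Finitely many small balls around them have total $\mu$-measure greater than $1/2$.

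\smallskip\noindent\textsc{(K4) Smooth maps.} Let $g$ be smooth, and let $\sigma$ be ergodic and hyperbolic and satisfy Pesin's Entropy Formula. For $\sigma$-almost every $x$, the manifold $W^u(x)$ lies in $\supp\sigma$, and almost all its points are in the basin of $\sigma$ \cite{LY}. The conditional measures on unstable manifolds and the stable holonomies are absolutely continuous \cite{LY,PS}.

\smallskip\noindent\textsc{(K5) Exchange of directions} \cite{BoV}. Given $f$ and $\eps>0$ there is $m_0$ with the following property. Suppose that $T_xM=Q\oplus Q'$ and $\|Df^{m_0}|_{Q'}\|\,\|(Df^{m_0}|_Q)^{-1}\|\ge\frac12$. Then there are linear maps $B_j$ of norm less than $\eps$ such that the composition of the maps $Df(f^jx)(I+B_j)$, $0\le j<m_0$, sends a nonzero vector of $Q$ into $Df^{m_0}Q'$.

\smallskip\noindent\textsc{(K6) Small boundaries} \cite{Lind}. If a homeomorphism of $M$ has countably many periodic points, then $M$ has a basis of open sets whose boundaries are null for all invariant measures.

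\smallskip
We also use elementary facts on chain recurrence. The space of classes is compact and totally disconnected. If $g_k\to f$ in $C^0$, every Hausdorff limit of classes of $g_k$ lies in a class of $f$.

\subsection{Good states}

\begin{Lem}\label{good}
For generic $f$, the support of a good state is a quasi-attractor, and a class carries at most one good state.
\end{Lem}

\begin{proof}
Let $\mu$ be good, and let $K\in\cK$ be a small neighbourhood of its support. By continuity of $G(\cdot,K)$, a $C^\infty$-generic $g$ that is $C^1$-close to $f$ has a state in $K$ close to $\mu$. Since $\mu$ is ergodic, most of the ergodic components of that state are close to $\mu$. Let $\sigma$ be one of them. By \textsc{(K3)}, Corollary \ref{generic} and Ruelle's inequality, $\sigma$ is hyperbolic, satisfies Pesin's Entropy Formula and is linked to some $q_a$.

By \textsc{(K4)} and the inclination lemma, the unstable manifold of the orbit of the continuation of $q_a$ lies in $\supp\sigma\subset K$. Let $g\to f$ and let $K$ shrink, along a sequence for which $a$ is constant. We find that $\supp\mu$ contains the closure of the unstable manifold of the orbit of $q_a$. This closure has a basis of trapping neighbourhoods, and $\supp\mu$ is transitive. So the two sets coincide and form a quasi-attractor.

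Now let $\mu_1,\mu_2$ be good states in one class, the unstable dimension of $\mu_2$ being at least that of $\mu_1$. A quasi-attractor contains the unstable manifolds of its points, so the periodic points given by \textsc{(K3)} for both measures lie in the class. Construct $\sigma_1,\sigma_2$ as above for the same $g$, linked to periodic orbits $O_1,O_2$.

By \textsc{(K1)} and the inclination lemma, some typical unstable manifold $W$ of $\sigma_2$ crosses $W^s(O_1)$ transversally. Near the crossing, foliate $W$ by discs of dimension $\dim W^u(O_1)$ transverse to $W^s(O_1)$. Their iterates accumulate on $W^u(O_1)$, so they cross the stable manifolds of a set of positive $\sigma_1$-measure. By \textsc{(K4)} and Fubini's Theorem, the basin of $\sigma_1$ has positive volume in $W$. Hence $\sigma_1=\sigma_2$. Letting $g\to f$ gives $\mu_1=\mu_2$.
\end{proof}

Let $\cD=\{0=d_0<d_1<\dots<d_b=d\}$ be a set of integers containing $u$. An invariant set is \emph{$\cD$-dominated} if it has dominated splittings of all the indices $d_1,\dots,d_{b-1}$. Its tangent bundle then splits as $E_1\oplus\dots\oplus E_b$, from the strongest bundle to the weakest, and $F_i=E_1\oplus\dots\oplus E_i$ has dimension $d_i$. We shall prove, by descending induction on $\cD$:
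\begin{equation}\label{induction}
\text{generically, every ergodic state with $\cD$-dominated support is good.}
\end{equation}
Theorem \ref{allgood} is the case $\cD=\{0,u,d\}$.

Assume \eqref{induction} for all the sets strictly containing $\cD$. Fix $K\in\cK$, and let $\cU$ be the open set of maps $g\in\cU(K,u)$ for which $\Lambda_g(K)$ is $\cD$-dominated. Let $X(g)$ be the union of the classes that have no dominated splitting of an index outside $\cD$. This set is compact and upper semicontinuous in $g$.

For generic $g\in\cU$, the ergodic states in $K$ outside $X(g)$ are good, by the induction hypothesis. The supports of those in $X(g)$ have no dominated splitting of an index outside $\cD$. Otherwise such a state would be good, and its support would be a whole class by Lemma \ref{good}.

\subsection{Equalization of the exponents}

\begin{Lem}\label{equal}
For generic $f\in\cU$, every ergodic state in $G(f,K\cap X(f))$ has a single Lyapunov exponent in each bundle $E_i$.
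\end{Lem}

\begin{proof}
\emph{Step 1: a measure of the spread.} For a linear map $B$, the function $p\mapsto L_p(B)=\log\|\wedge^pB\|$ is concave. Subtract from it its piecewise linear interpolation at the points of $\cD$, and call $\Gamma(B)$ the resulting nonnegative vector. Put $\xi_n=\Gamma(Dg^n)/n$.

On $\Lambda_g(K)$, each $L_p(Dg^n)$ is subadditive, and it is additive up to a bounded error if $p\in\cD$. By convexity, $n|\xi_n|^2$ and $n(|\xi_n|^2-S)^+$, for any $S\geq0$, are subadditive up to a bounded error. Hence
$$s(g,\nu)=\lim_n\int|\xi_n|^2d\nu=\inf_n\Big(\int|\xi_n|^2d\nu+\frac Cn\Big)$$
is upper semicontinuous. It vanishes exactly when the exponents in each $E_i$ coincide almost everywhere. So it suffices to show that the maximum of $s(g,\cdot)$ on $G(g,K\cap X(g))$ can be made arbitrarily small by a small perturbation of a generic $f$. Maxima over empty sets are taken to be zero.

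\smallskip\noindent\emph{Step 2: admissible perturbations.} Fix a small $\eps>0$. Call $x$ \emph{$m$-flexible} for $g$ if the following holds for every $p\notin\cD$, every $p$-plane $Q$ at $x$ and every $(d-p)$-plane $Q'$ at $g^mx$. There are $B_j$ of norm less than $\eps$ such that the composition of the maps $Dg(g^jx)(I+B_j)$, $0\le j<m$, sends a nonzero vector of $Q$ into $Q'$. This condition is open in $(g,x)$, and it persists when $m$ increases.

If $x$ is not $m$-flexible for any $m$, compactness gives a pair of complementary planes at $x$ whose images fail the hypothesis of \textsc{(K5)} at all future times. Then $\omega(x)$ has a dominated splitting of an index outside $\cD$. Therefore, by Dini's Theorem, we can fix $m$ such that the $m$-flexible points of $f$ have measure greater than $3/4$ for all states in $G(f,K\cap X(f))$.

Choose disjoint compact sets $M_1,M_2$ such that each class of $f$ lies in the interior of one of them, and $M_1$ is a small neighbourhood of $X(f)$. The preceding bound then holds on $G(f,K')$, where $K'=K\cap M_1$. There is $\eps_1>0$ such that $X(g)\subset M_1$ whenever $g$ is $\eps_1$-close to $f$ in $C^0$ on $M$ and in $C^1$ on $M_2$.

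Let $W(g)$ be the open set of $m$-flexible points $x$ such that the $1$-jets of $g$ and $f$ differ by less than $\eps$ at $x,\dots,g^{m-1}x$. For a large constant $C_6$, let $\cA$ be the set of maps $g$ such that:
\begin{itemize}
\item $g$ is $C_6\eps$-close to $f$ in $C^1$, and $\eps_1$-close to $f$ in the sense above;
\item $\nu(W(g))>1/2$ for every $\nu\in G(g,K')$.
\end{itemize}
This set is open and contains $f$. Let $S(g)$ be the maximum of $s(g,\cdot)$ on $G(g,K')$. We must show that $S_*=\inf_\cA S$ is zero.

Suppose $S_*>0$. Fix $\delta$ small in terms of $S_*$, and then $\eta$ small in terms of $\delta,S_*$ and $m$. Take a generic $g\in\cA$ with $S=S(g)<S_*+\eta$. By subadditivity and compactness, we can choose $n_0$, and then $n\gg n_0,m$, such that all $\nu\in G(g,K')$ satisfy
\begin{equation}\label{uniform}
\int|\xi_{n_0}|^2d\nu+\frac C{n_0}<S+\eta,\qquad\int(|\xi_n|^2-S)^+d\nu<\eta.
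\end{equation}
The second inequality uses that the ergodic components of states are states.

\smallskip\noindent\emph{Step 3: one exchange.} Put $l=2n+m$. For $x\in W(g)\cap\Lambda_g(K')$ let $B_-=Dg^n(g^{-n}x)$ and $B_+=Dg^n(g^mx)$, and let $v^\pm=\Gamma(B_\pm)/n$. For $p\notin\cD$, the logarithmic gap between the $p$-th and $(p+1)$-th singular values of $B_\pm$ is $n\gamma_p(v^\pm)$, where $\gamma_p(v)=2v_p-v_{p-1}-v_{p+1}$.

Let $Q$ be the image of the most expanded $p$-plane of $B_-$, and $Q'$ the least expanded $(d-p)$-plane of $B_+$. Flexibility gives a perturbed product $B_*$ with $B_*Q\cap Q'\ne0$. The contribution of the top singular directions to $\wedge^p(B_+B_*B_-)$ vanishes, so
$$L_p(B_+B_*B_-)\le L_p(B_+)+L_p(B_-)-n\min\big(\gamma_p(v^+),\gamma_p(v^-)\big)+Cm.$$
There is $c_1>0$, depending only on $d$, such that for some $p\notin\cD$
$$\big|v^++v^--\min(\gamma_p(v^+),\gamma_p(v^-))\,e_p\big|^2\le2(1-c_1)\big(|v^+|^2+|v^-|^2\big).$$
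This follows from homogeneity and compactness. With $c_1=0$ the inequality is strict if $v^+\ne v^-$, and also if $v^+=v^-\ne0$, because then some gap is positive. We use this $p$.

Consider now any map in $\cA$, and an orbit segment of length $l$ in its maximal invariant set in $K$ along which the derivatives are close enough to the ones just chosen. By the preceding inequalities, the segment satisfies
\begin{equation}\label{gain}
l|\xi_l|^2\le(1-c_1)\,n\big(|v^+|^2+|v^-|^2\big)+Cm.
\end{equation}

\smallskip\noindent\emph{Step 4: the pattern.} Let $W'=W(g)\cap\{|\xi_n\circ g^{-n}|^2>S/2\}$. Remove from $M$ a neighbourhood of the periodic points of period at most $l$ that has measure less than $\eta$ for all states in $K'$. By \textsc{(K6)}, cover the rest by finitely many very small sets with null boundaries. Keep those that contain a point $x_a\in W'\cap\Lambda_g(K')$. From each in turn, remove the iterates $g^j$, $|j|\le l$, of the sets already constructed. We obtain sets $O_a$ whose union $O$ is disjoint from its first $l$ iterates, and
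\begin{equation}\label{marker}
(2l+1)\,\nu(O)\ge\nu(W')-\eta\quad\text{for all }\nu\in G(g,K').
\end{equation}
Take compact sets $O_a'\subset\operatorname{int}O_a$ whose union $O'$ satisfies $\nu(O\setminus O')<\eta/l$ for these states.

Let $B(x)$ be a smooth field of linear maps of norm less than $\eps$, supported in the sets $g^j(\operatorname{int}O_a)$, $0\le j<m$. On $g^jO'_a$, let it be very close to the map $B_j$ chosen in Step 3 for $x_a$. Let $V(x,\zeta)=\chi(\zeta)B(x)\pi_x\zeta$, where $\pi_x$ is the orthogonal projection onto $T_xM$ and $\chi$ is a fixed cutoff equal to $1$ for $|\zeta|\le1/2$. Then $\mathsf A(x,\zeta_j)=B(x)$ with probability at least a constant $c_2>0$.

Apply Proposition \ref{random}\textsc{b)} to $g$ and $V$. The maps $g_k$ belong to $\cA$ for large $k$. Indeed, $V$ is supported where $g$ is $\eps$-close to $f$, and away from $M_2$. Moreover, it affects a part of $W(g)$ of measure at most $2m/l$.

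\smallskip\noindent\emph{Step 5: the spread decreases.} Let $\nu_k\in G(g_k,K')$ converge to $\nu\in G(g,K')$.

Suppose first that $l\nu(O)\le\delta$. Then $\nu(W')<1/4$ by \eqref{marker}, so $|\xi_n|^2\le S/2$ on a set of measure greater than $1/4$. By \eqref{uniform}, $\int|\xi_n|^2d\nu\le7S/8+\eta$. The segments of length $n$ that meet the support of $V$ have measure at most $\delta$. By (iii),
$$\limsup_ks(g_k,\nu_k)\le7S/8+\eta+C\delta+C/n<S_*.$$

Suppose now that $l\nu(O)>\delta$. Let $\psi_k=|\xi_{n_0}|^2+C/n_0$, computed for $g_k$. On any segment of length $t$, subadditivity gives $t|\xi_t|^2\le S_t\psi_k+Cn_0$. By (iii) and \eqref{uniform}, $\limsup\int\psi_k\,d\nu_k\le S+2\eta$.

Again by (iii), the visits to a small neighbourhood of $O'$ around which \eqref{gain} holds have asymptotic frequency at least $c_2^m(\delta-\eta)/l$. The corresponding segments are disjoint. On each of them, \eqref{gain} improves the bound $S_l\psi_k$ by at least $c_1nS/2-C(n_0+m)$. Cutting long orbits at the ends of these segments gives
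$$\limsup_ks(g_k,\nu_k)\le S+2\eta-c_1c_2^m\delta S/10<S_*.$$
Thus $S(g_k)<S_*$ for large $k$, which is a contradiction.
\end{proof}

\subsection{Removal of the zero exponents}

For $g\in\cU$ put $a_i(g,\nu)=\int\log|\det Dg|_{E_i}|\,d\nu$. These functions are continuous. By domination $a_i/\dim E_i$ is strictly decreasing in $i$, and by volume expansion $a_1>0$.

\begin{Lem}\label{shift}
Let $f\in\cU$ be generic. There is $c_3>0$ such that, for every $i\ge2$ and every small $\eps>0$, there are patterns $V_i^-$ and $V_i^+$, with $|\partial_\zeta V_i^\pm|=O(\eps)$, that have the following effect in Proposition \ref{random}\textsc{b)}. If $\nu_k\to\nu$, then for large $k$ all the differences $a_j(g_k,\nu_k)-a_j(f,\nu)$ are $O(\eps^2)$, and
$$\pm\big(a_i(g_k,\nu_k)-a_i(f,\nu)\big)>c_3\eps^2.$$
This depends only on the values of the pattern over the support of $\nu$.
\end{Lem}

\begin{proof}
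Consider first any pattern of size $O(\eps)$. Write $\mathsf A$ in blocks for the splitting into $F_j$ and the sum of the remaining bundles. Under the random product in (iii), the image of $F_j$ is the graph of a linear map $L$ of norm $O(\eps)$, determined by the previous vectors $\zeta$. Measure its volume by projection to $F_j$. One more step multiplies the volume by
$$|\det Df|_{F_j}|\,\det(I+\mathsf A_{11}+\mathsf A_{12}L).$$
Integration by parts in $\zeta$ gives $\EE\mathsf A=0$ and $\EE\tr(\mathsf A_{11}^2)=\EE\tau_j^2$, where $\tau_j=\tr\mathsf A_{11}$. So the logarithm of the second factor has conditional mean $-\frac12\EE\tau_j^2+O(\eps^3)$. Apply (iii) to $L_{d_j}/n$ with $n\ge\eps^{-3}$. It follows that $a_1+\dots+a_j$ changes by
$$-\frac12\int\EE\tau_j^2\,d\nu+O(\eps^3).$$

Let $\Psi\ne0$ be a smooth radial function supported in the unit ball of $\mathbb R^q$. Let $\nabla_i$ and $\Delta_i$ be the gradient and the Laplacian in $\zeta$ along $E_i(x)\subset\mathbb R^q$. Take
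$$V_i^-=\eps\nabla_i\Psi,\qquad V_i^+=\eps(\nabla_1\Delta_i\Psi-\nabla_i\Delta_1\Psi).$$
For $V_i^-$ we have $\tau_j=0$ if $j<i$, and $\tau_j=\eps\Delta_i\Psi$ if $j\ge i$. For $V_i^+$ we have $\tau_j=\eps\Delta_1\Delta_i\Psi$ if $j<i$, and $\tau_j=0$ if $j\ge i$. By the Fourier transform and compactness, the $L^2$ norms of $\Delta_i\Psi$ and $\Delta_1\Delta_i\Psi$ are bounded away from zero. This gives the stated changes. Finally, approximate these patterns within $O(\eps^2)$ by patterns smooth in $x$ and defined on all of $M$. This only affects the term $O(\eps^3)$.
\end{proof}

For a class $Y$ of $g\in\cU$, let $I(Y)$ be the set of indices $i$ such that $a_i$ vanishes at some point of $G(g,K\cap Y)$. Let $\iota(g)$ be the maximum of $\#I(Y)$ over the classes $Y\subset X(g)$. This integer is upper semicontinuous, so it is locally constant on an open dense subset of $\cU$.

\begin{Lem}\label{nonzero}
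$\iota=0$ on an open dense subset of $\cU$.
\end{Lem}

\begin{proof}
Suppose that $\iota\ge1$ is constant on an open set, and take a generic $f$ in it. Let $Y\subset X(f)$ be a class with $\#I(Y)=\iota$, and let $i_-$ and $i_+$ be the least and the greatest elements of $I(Y)$. The set $G(f,K\cap Y)$ is convex. So on it $a_i>0$ for $i<i_-$, and $a_i<0$ for $i>i_+$.

We claim that
\begin{equation}\label{side}
a_{i_+}\le0\text{ on }G(f,K\cap Y),\quad\text{or}\quad a_{i_-}\ge0\text{ on }G(f,K\cap Y).
\end{equation}
Otherwise there would be an ergodic state with $a_{i_+}>0$ and another with $a_{i_-}<0$. No $a_i$ vanishes on either of them, so both are good by Lemma \ref{equal}. This contradicts Lemma \ref{good}.

There is $\beta>0$ such that, for all these classes $Y$, we have $|a_j|>\beta$ on $G(f,K\cap Y)$ whenever $j\notin I(Y)$. If not, a limit of such classes would lie in a class of $X(f)$ with $\iota+1$ indices. Choose $\eps$ so small that the changes in Lemma \ref{shift} are less than $\beta/2$, and that the perturbations remain in the open set.

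To each class $Y$ of $f$ we attach a pattern and a neighbourhood $\widehat Y$ in the chain recurrent set. We take $\widehat Y$ to be a relatively open and closed union of classes.
\begin{itemize}
\item If $Y\not\subset X(f)$, take $\widehat Y$ disjoint from $X(f)$, and the pattern $0$.
\item If $Y\subset X(f)$ and $\#I(Y)<\iota$, take $\widehat Y$ such that $a_j\ne0$ on $G(f,K\cap\widehat Y)$ for $j\notin I(Y)$, and the pattern $0$.
\item If $Y\subset X(f)$ and $\#I(Y)=\iota$, take the pattern $V^-_{i_+}$ or $V^+_{i_-}$, according to \eqref{side}. Take $\widehat Y$ such that, on $G(f,K\cap\widehat Y)$, we have $|a_j|>\beta$ for $j\notin I(Y)$, and $a_{i_+}<c_3\eps^2/2$ or $a_{i_-}>-c_3\eps^2/2$ respectively.
\end{itemize}
Extract a finite cover and refine it to a partition. Join the corresponding patterns by cutoffs in $x$ with disjoint supports, and apply Proposition \ref{random}\textsc{b)}.

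For large $k$, each class of $g_k$ lies near one element of the partition. In the first case it is outside $X(g_k)$, because $g_k\to f$ in $C^1$ there. In the second case its set of indices is contained in $I(Y)$. In the third case, by (ii) and Lemma \ref{shift}, its set of indices is strictly contained in $I(Y)$. So $\iota(g_k)<\iota$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{allgood}]
By Lemmas \ref{equal} and \ref{nonzero}, for generic $f\in\cU$ each ergodic state in $K\cap X(f)$ has a single nonzero exponent in every $E_i$. So it is good. The other ergodic states in $K$ are good by the induction hypothesis. Since $\cK$ is countable and contains arbitrarily small neighbourhoods of every support, \eqref{induction} follows.
\end{proof}

\subsection{End of the proofs of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}

We take $f$ generic in all the senses above, for all the indices $u$.

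\begin{proof}[Proof of Theorem \ref{thm3}]
If $G(f,\Lambda)$ is empty, then \textsc{a)} holds by Lemma \ref{basic}\textsc{b)}. Otherwise, by Corollary \ref{generic}, Theorem \ref{allgood} and Lemma \ref{good}, it consists of a single good state $\mu$, and $\Lambda=\supp\mu$ is a quasi-attractor.

Let $V$ be a small trapping neighbourhood of $\Lambda$. By semicontinuity, every ergodic state $\nu$ in $\overline V$ is close to $\mu$. So it is linked to one of the points $q_a\in\Lambda$ of \textsc{(K3)}. Its support is a quasi-attractor, hence contains $q_a$ and equals $\Lambda$. Therefore $G(f,\overline V)=\{\mu\}$. By Lemma \ref{basic}\textsc{b)}, almost every point of $V$ is in the basin of $\mu$.

It remains to prove Pesin's Entropy Formula. Let a compact invariant set have a dominated splitting $E'\oplus F'$. For almost every $x$ with $\omega(x)$ in this set, every limit of $\sigma_n(x)$ has entropy at least the integral of $\log|\det Df|_{F'}|$; see \cite{CCE1} and \cite[Appendix A]{CYZ}. Apply this on $\Lambda_f(\overline V)$, with $F'$ the extension of the unstable bundle of $\mu$. Ruelle's inequality gives the opposite bound.
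\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
An attractor is an isolated class. If it is a sink, take its periodic measure. Otherwise Theorem \ref{thm3} applies, by \textsc{(K2)}, and alternative \textsc{a)} is impossible. Every point of the basin eventually enters the neighbourhood in alternative \textsc{b)}. This gives \textsc{a)}--\textsc{c)}. The basin of any measure supported on $\Lambda$ is contained in the basin of $\Lambda$, so \textsc{c)} implies uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
All the classes are isolated, and every set $\omega(x)$ lies in one of them. A source attracts only its own orbit. By \textsc{(K2)} and Theorem \ref{thm3}, each of the other classes is an attractor or attracts a set of zero volume. So \textsc{a)} follows from Theorem \ref{thm1}.

Let $g$ be $C^\infty$-generic and $C^1$-close to $f$. Each of its $\omega$-limit sets lies near a class of $f$. Sinks and sources persist. Near a class of $f$ without states, $g$ has no states, so such a neighbourhood retains only a null set of orbits. Near a nontrivial attractor with measure $\mu$, every ergodic state of $g$ is close to $\mu$. As in Lemma \ref{good}, it is hyperbolic, satisfies Pesin's Entropy Formula and is linked to some $q_a$. The orbits of the $q_a$ are homoclinically related by \textsc{(K1)}, so the argument of that lemma shows that all these states coincide. Lemma \ref{basic}\textsc{b)} now gives \textsc{b)}.
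\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Here $M$ is an attractor, and $G(f,M)$ consists of the measure $\mu$ of Theorem \ref{thm1}. If $\nu$ is weak pseudo-physical, then it is invariant, and \eqref{volume} and Markov's inequality give $\int\varphi\,d\nu\le P(f,M,\varphi)$ for every $\varphi$. So $\nu$ is a state, and $\nu=\mu$.
\end{proof}

\end{document}
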